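\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rk}{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Var}{Var}

\title{Cutoff for Affine Random Walks on Discrete Tori}
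\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a nonsingular $d\times d$ integer matrix with no root of unity among its eigenvalues. We study the walk $X_t=AX_{t-1}+B_t \bmod n$ on $(\bZ/n\bZ)^d$, with iid finitely supported increments. Under the natural nondegeneracy conditions, we prove that it has a cutoff at time $\kappa^{-1}\log n$ for almost all $n$ and for almost all primes $n$, with a window at most $(\log n)^{1/2+o(1)}$. The constant $\kappa$ is the smallest entropy rate per dimension of a quotient of the walk on $\bQ^d$. For $d\geq 2$ this sharpens the bound $O(\log n)$ of Dubail and Massouli\'e, which required $A$ to be hyperbolic and unimodular. For $d=1$ it removes the entropy hypothesis from a theorem of Eberhard and Varj\'u and answers a question of theirs. We also extend the bound $O(\log n\log\log n)$, valid for all $n$, to these matrices, and show that it is sharp whenever $A$ is hyperbolic and unimodular. The main tools are a random erasure of increments, the determinant method, and a zero estimate for sums of independent vectors.
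\end{abstract}

\section{Introduction, main results}

Chung, Diaconis and Graham \cite{CDG} discovered that doubling the position of a lazy simple random walk on $\bZ/n\bZ$ at every step brings its mixing time down from order $n^2$ to $O(\log n\log\log n)$ for odd $n$, and to $O(\log n)$ for almost all odd $n$. Dubail and Massouli\'e \cite{DM} obtained the same two bounds on $(\bZ/n\bZ)^d$, with a hyperbolic matrix of $\GL_d(\bZ)$ in place of the doubling map. In this paper we find the mixing time itself for almost all $n$, in every dimension, and we assume neither hyperbolicity nor invertibility over $\bZ$.

\bigskip

Fix $d\geq 1$, a $d\times d$ integer matrix $A$ with $\det A\neq 0$, and a finitely supported probability measure $\mu$ on $\bZ^d$. With $(B_t)_{t\geq0}$ iid of law $\mu$, define a Markov chain on $\bT_n:=(\bZ/n\bZ)^d$ by
\[
X_0:=0,\qquad X_t:=AX_{t-1}+B_t \bmod n .
\]
Write $P^t$ for the law of $X_t$, $U$ for the uniform measure, and
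\[
\Delta_n(t):=\|P^t-U\|_{\mathrm{TV}}=\frac12\sum_{x\in\bT_n}|P^t(x)-n^{-d}|.
\]
Let $\Lambda$ be the group generated by the vectors $A^j(b-b')$, for $j\geq0$ and $b,b'\in\supp\mu$. Our standing assumption is that
\begin{equation}\label{eq:hyp}
\text{$\Lambda$ has rank $d$, and no eigenvalue of $A$ is a root of unity.}
\end{equation}
We call $n$ \emph{admissible} if it is coprime with $\det A$ and with the index $[\bZ^d:\Lambda]$. In that case $U$ is stationary, so $\Delta_n(t)$ is non-increasing in $t$.

The variable $X_t$ is distributed as the reduction modulo $n$ of
\[
Y_t:=\sum_{j=0}^{t-1}A^jB_j\in\bZ^d .
\]
Let $H$ denote Shannon entropy. For a subspace $V\subseteq\bQ^d$, put $H_t(V):=H(Y_t\bmod V)$. If $V$ is $A$-invariant, this sequence is subadditive. We can therefore define
\begin{equation}\label{eq:kappa}
h(V):=\lim_{t\to\infty}\frac{H_t(V)}{t}=\inf_{t\geq1}\frac{H_t(V)}{t},
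\qquad
\kappa:=\inf_{V\neq\bQ^d,\ AV=V}\ \frac{h(V)}{\codim V}.
\end{equation}
We shall see that $\kappa>0$. If the characteristic polynomial of $A$ is irreducible, then simply $\kappa=\lim H(Y_t)/(dt)$. Below, $C$ and $c$ are positive constants depending only on $A$ and $\mu$, unless stated otherwise.

\begin{thm}\label{thm:cutoff}
Assume \eqref{eq:hyp}.
\begin{enumerate}[label=(\roman*)]
\item For every admissible $n\geq2$ and every $s>0$,
\[
t\leq \kappa^{-1}\log n-s\sqrt{\log n}\quad\Longrightarrow\quad \Delta_n(t)\geq 1-C/s^2 .
\]
\item For every admissible $n$ outside a set which has $O(N/\log^2N)$ elements in $[1,N]$,
\[
t\geq \kappa^{-1}\log n+\sqrt{\log n}\,(\log\log n)^4\quad\Longrightarrow\quad \Delta_n(t)\leq C/\log n .
\]
\end{enumerate}
In particular there is a cutoff at time $\kappa^{-1}\log n$, both for almost all admissible integers and for almost all primes.
\end{thm}

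\begin{rk}
Neither half of \eqref{eq:hyp} can be dropped. The law $P^t$ is carried by a coset of the image of $\Lambda$, so the conditions on $\Lambda$ are needed for convergence to $U$. If some eigenvalue is a root of unity, a power of $A^\top$ fixes a primitive integer vector $x$. Then $\langle x,Y_t\rangle$ has variance $O(t)$, and mixing takes at least $cn^2$ steps, as observed in \cite{Asci2}.
\end{rk}

\begin{rk}
The term $\sqrt{\log n}\,(\log\log n)^4$ in (ii) cannot in general be replaced by $O(\sqrt{\log n})$. Take $d=1$, $A=2$ and $\mu$ Bernoulli of parameter $1/3$. The logarithm of the probability of the value taken by $Y_t$ is then a sum of $t$ non-constant iid variables. The central limit theorem and the proof of (i) show that, for each fixed $s$, the distance at time $\kappa^{-1}\log n+s\sqrt{\log n}$ stays bounded away from $0$.
\end{rk}

The other two results concern the worst moduli. The first extends \cite[Theorem 1]{DM} to all matrices allowed by \eqref{eq:hyp}. It confirms the conjecture of \cite[Remark 2]{DM} that unimodularity is unnecessary, and it also permits eigenvalues on the unit circle.

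\begin{thm}\label{thm:all}
Assume \eqref{eq:hyp}. If $t\geq C\log n\log\log n$, then $\Delta_n(t)\to0$ as $n\to\infty$ through admissible integers.
\end{thm}

It is conjectured in \cite[Remark 5]{DM} that the factor $\log\log n$ is needed for certain increments. In the setting of that paper, it is needed for all of them. Recall that $A$ is hyperbolic when none of its eigenvalues lies on the unit circle.

\begin{thm}\label{thm:slow}
Suppose that $A\in\GL_d(\bZ)$ is hyperbolic and $\Lambda$ has rank $d$. Along an infinite sequence of admissible $n$, one has $\Delta_n(t)\to1$ for $t\leq c\log n\log\log n$.
\end{thm}

\subsection{Relations with previous work}

In dimension $d\geq2$, upper bounds of order $(\log n)^2$ go back to Asci \cite{Asci1,Asci2} and to Hildebrand and McCollum \cite{HM}. As far as we know, the best general bounds were those of \cite{DM}. They are proved with Markov partitions, and for typical $n$ they leave an unspecified constant factor between the upper and lower bounds.

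The closest result to Theorem \ref{thm:cutoff} is due to Eberhard and Varj\'u \cite{EV}. For $d=1$ and $A=a\geq2$, they used the large sieve to prove cutoff at time $\kappa^{-1}\log n$ under the hypothesis $\kappa>\frac12\log a$. Without it, they obtained the upper bound $(2+o(1))\kappa^{-1}\log n$ for most primes in a logarithmic sense. They expected the hypothesis to be unnecessary, and asked \cite[Open Problem 8.1]{EV} whether uniform increments in $\{0,1\}$ give the mixing time $(1+o(1))\log_2n$ for every $a$ and almost all $n$ coprime with $a$. Here $\kappa=\log2$, so Theorem \ref{thm:cutoff} gives a positive answer. Our lower bound follows their argument, and we also borrow from them the idea of discarding heavy atoms before estimating an $\ell^2$ norm. In another direction, Breuillard and Varj\'u \cite{BV} proved cutoff for most primes $p$ and most multipliers in $\mathbb F_p^\times$, assuming the Riemann hypothesis for Dedekind zeta functions.

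Several other ideas have antecedents. The erasure of increments is related to the comparison with a lazier walk in \cite{KKS}. The principle that an ill-distributed set of integer points lies on a hypersurface of low degree comes from the inverse sieve theorems of Helfgott and Venkatesh \cite{HV} and Walsh \cite{Walsh}; see also \cite{KT} for a related statement about polynomials over finite fields. We prove a version for large composite moduli with the determinant method of Heath-Brown \cite{HB} and Salberger \cite{Sal}. Our zero estimate is modelled on those of transcendence theory \cite{Phi}, where the obstruction is also a stabilizer. Those estimates assume vanishing on a $d$-fold sumset, which here would cost a factor $d$ in the time.

\subsection{Discussion}

\paragraph{Examples.}
For the Fibonacci walk $x_{t+1}=x_t+x_{t-1}+b_{t+1}$ of \cite{CD}, take $b_t$ uniform in $\{0,1\}$. The entropy rate is that of $\sum_j\phi^jb_j$, with $\phi$ the golden ratio, and equals $0.9957\ldots\times\log\phi$ by \cite{AZ}. So the pair $(x_t,x_{t-1})$ has a cutoff at time $2.008\ldots\times\log_\phi n$ for almost all $n$. For an example where a proper quotient is the bottleneck, take $A=\mathrm{diag}(2,3)$ and $\mu$ uniform on $\{0,1\}\times\{0,1,2\}$. Then $\kappa=\log 2$, which is less than $\frac12h(0)=\frac12\log6$.

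\paragraph{The window.}
We do not know whether $(\log\log n)^4$ can be replaced by an arbitrary function tending to infinity if one only asks that $\Delta_n(t)\to0$. We also do not determine the profile of the cutoff.

\paragraph{Organization of the paper.}
Section \ref{sec:lower} studies the entropies $H_t(V)$ and gives the lower bound. Section \ref{sec:all} introduces a coding of frequencies and proves Theorem \ref{thm:all}. Section \ref{sec:cutoff} completes the proof of Theorem \ref{thm:cutoff}, and Section \ref{sec:slow} proves Theorem \ref{thm:slow}. The proof of the zero estimate is deferred to Section \ref{sec:zero}.

\section{Entropy and the lower bound: proof of Theorem \ref{thm:cutoff}(i)}\label{sec:lower}

From now on we assume that $0\in\supp\mu$ and $\Lambda=\bZ^d$. This loses no generality. Translating $\mu$ translates $Y_t$ deterministically, so we may take $0\in\supp\mu$, and then $Y_t\in\Lambda$. For admissible $n$, the map $\Lambda/n\Lambda\to\bT_n$ is an isomorphism. Working in a basis of $\Lambda$ therefore changes neither $\Delta_n(t)$ nor $\kappa$. We write $|\cdot|$ for the sup norm.

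For any two subspaces of $\bQ^d$,
\begin{equation}\label{eq:submod}
H_t(V\cap V')+H_t(V+V')\leq H_t(V)+H_t(V').
\end{equation}
Indeed, the classes of $Y_t$ modulo $V$ and $V'$ together determine its class modulo $V\cap V'$, and each of them determines its class modulo $V+V'$. The next lemma uses \eqref{eq:submod} as in the construction of Harder--Narasimhan filtrations.

\begin{lem}\label{lem:entropy}
\begin{enumerate}[label=(\roman*)]
\item The infimum defining $\kappa$ is attained, and $\kappa>0$.
\item For all $t\geq1$ and all subspaces $V$, invariant or not, $H_t(V)\geq\kappa t\codim V-C$.
\item If $V$ is invariant, then $H_t(V)\leq h(V)t+C_V\log(t+2)$ for all $t\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) On invariant subspaces, $\psi(V):=h(V)-\kappa\codim V$ is nonnegative, so \eqref{eq:submod} gives $\psi(V\cap V')\leq\psi(V)+\psi(V')$. Let $k\geq1$ be the largest integer for which there are invariant subspaces $V_i$ of codimension $k$ with $\psi(V_i)\to0$. Since $\psi(V_i\cap V_{i+1})\to0$, maximality forces $V_i=V_{i+1}$ for large $i$. So the infimum is attained at some $V$.

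By Kronecker's theorem and \eqref{eq:hyp}, the action of $A$ on $\bQ^d/V$ has an eigenvalue $\lambda$ with $|\lambda|>1$. Let $\varphi\neq0$ be a complex linear form vanishing on $V$ with $\varphi\circ A=\lambda\varphi$. Since $\varphi$ does not vanish on $\Lambda$, the variable $\varphi(B_0)$ is not constant. For a large fixed $m$, the sum $\sum_{i<r}\lambda^{mi}\varphi(B_{mi})$ determines each of its terms, whatever $r$ is. Conditioning on the other increments gives $H_{mr}(V)\geq rH(\varphi(B_0))$, so $h(V)>0$.

(ii) We can write $Y_{t+1}=B_0+AY_t'$ with $Y'_t$ distributed as $Y_t$. Hence
\[
H_t(AV)\leq H_{t+1}(AV)\leq H_t(V)+H(\mu).
\]
For fixed $t$, the function
\[
\Psi(V):=H_t(V)-\kappa t\codim V+H(\mu)\dim V\codim V
\]
takes finitely many values. Let $V$ minimize it. If $i:=\dim V-\dim(V\cap AV)$ were positive, \eqref{eq:submod} would give
\[
\Psi(V\cap AV)+\Psi(V+AV)\leq\Psi(V)+\Psi(AV)-2i^2H(\mu)\leq2\Psi(V)-H(\mu),
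\]
a contradiction. So $V$ is invariant, and $\min\Psi\geq0$ by \eqref{eq:kappa}.

(iii) Passing to the lattice $\bZ^d/(V\cap\bZ^d)$, we may assume $V=0$. Write $Y_{2t}=Y_t+A^tY_t'$, with $Y'_t$ an independent copy of $Y_t$. Given $Y_{2t}$, two possible values of $Y_t'$ differ by an integer vector of the form
\[
z=\sum_{j=0}^{t-1}A^jb_j=\sum_{j=1}^{t}A^{-j}b_j',\qquad b_j,b'_j\in\supp\mu-\supp\mu .
\]
Project the first expression on the generalized eigenspaces with $|\lambda|\leq1$, and the second on the remaining ones. This gives $|z|\leq Ct^d$. Therefore $H(Y_{2t})\geq2H(Y_t)-C\log(2t)$ for $t\geq1$. Iterating,
\[
h(0)\geq\frac{H(Y_t)}t-C\sum_{i\geq1}\frac{\log(2^it)}{2^it},
\]
which is the claim.
\end{proof}

The following variance bound is that of \cite[Section 2]{EV}. We include the proof because we need it in arbitrary quotients.

\begin{lem}\label{lem:var}
Let $Z_1,\dots,Z_t$ be independent discrete random variables in an abelian group, all of whose atoms have mass at least $\alpha$. If $p$ is the law of $Z=\sum Z_j$, then $\Var(\log p(Z))\leq(2+\log^2\alpha)\,t$.
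\end{lem}

\begin{proof}
Let $p_j$ be the law of $Z-Z_j$ and $u_j:=\log p(Z)-\log p_j(Z-Z_j)$. Then $u_j\geq\log\alpha$, and $\bE[e^{u_j}\mid Z_j]\leq\sum_yp(y+Z_j)=1$. Since $u_j^2\leq\log^2\alpha+2e^{u_j}$, the claim follows from the Efron--Stein inequality $\Var(\log p(Z))\leq\sum_j\bE u_j^2$; see \cite{BLM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}(i)]
We may assume that $s$ exceeds a large constant. Let $V$ attain $\kappa$, let $k=\codim V$, and let $\pi:\bZ^d\to\bZ^k$ be a surjective homomorphism with kernel $V\cap\bZ^d$. Put $a=\kappa s\sqrt{\log n}$. By Lemma \ref{lem:entropy}(iii), the law $p$ of $\pi(Y_t)$ has entropy at most $k\log n-3a/4$. By Lemma \ref{lem:var} and Chebyshev's inequality, the set $G=\{y:p(y)\geq n^{-k}e^{a/2}\}$ satisfies $p(G)\geq1-C/s^2$. On the other hand $|G|\leq n^ke^{-a/2}$. So the event $\{\pi(x)\in G\bmod n\}$ has uniform measure at most $e^{-a/2}\leq C/s^2$.
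\end{proof}

\section{An upper bound for every modulus: proof of Theorem \ref{thm:all}}\label{sec:all}

\subsection{Fourier analysis}

Let $M:=A^\top$ and $\bT^d:=\bR^d/\bZ^d$. The dual of $\bT_n$ is $\bT_n^*:=n^{-1}\bZ^d/\bZ^d\subset\bT^d$, and $M$ is an automorphism of it when $n$ is admissible. Write $\hat\nu(\xi)=\sum_x\nu(x)e^{2i\pi\langle x,\xi\rangle}$. For any signed measure $\nu$ on $\bT_n$, Cauchy--Schwarz and Parseval give
\begin{equation}\label{eq:parseval}
\|\nu\|_1^2\leq n^d\sum_{x\in\bT_n}\nu(x)^2=\sum_{\xi\in\bT_n^*}|\hat\nu(\xi)|^2 .
\end{equation}
By independence, $\widehat{P^t}(\xi)=\prod_{j<t}\hmu(M^j\xi)$. We set $f:=1-|\hmu|^2$.

\subsection{Digits}

For $\xi\in\bT^d$, let $x_j(\xi)\in[-\frac12,\frac12)^d$ be the representative of $M^j\xi$. The \emph{digits} of $\xi$ are
\[
z_j(\xi):=Mx_j(\xi)-x_{j+1}(\xi),\qquad j\geq0 .
\]
They belong to a fixed finite subset of $\bZ^d$, and applying $M$ to $\xi$ shifts them. Let $w_k(\xi)$ be the number of nonzero digits among the first $k$. Finally, for $k\geq1$, define
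\[
\|x\|_k:=\max_{0\leq j<k}|M^jx|,\qquad R_k:=\min_{x\in\bZ^d\smallsetminus\{0\}}\|x\|_k .
\]

\begin{lem}\label{lem:digits}
\begin{enumerate}[label=(\roman*)]
\item $\sum_{j<k+d}f(M^j\xi)\geq c\,w_k(\xi)$.
\item If $\xi$ and $\xi'$ have the same first $k$ digits, then $\|x_0(\xi)-x_0(\xi')\|_k\leq1$.
\item $R_k\geq ce^{\kappa k}/k$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By Cayley--Hamilton, the vectors $A^ib$ with $i<d$ and $b\in\supp\mu$ generate $\bZ^d$. So the continuous function $\sum_{i<d}f\circ M^i$ on $\bT^d$ vanishes only at $0$. If $z_j(\xi)\neq0$, then $|Mx_j(\xi)|\geq1/2$, so $M^j\xi$ is bounded away from $0$ and $\sum_{i<d}f(M^{i+j}\xi)\geq c$. Now sum over $j<k$.

(ii) By induction, $M^j(x_0(\xi)-x_0(\xi'))=x_j(\xi)-x_j(\xi')$ for $j\leq k$.

(iii) For a nonzero integer vector $x$, the integer $\langle x,Y_k\rangle=\sum_{j<k}\langle M^jx,B_j\rangle$ takes at most $Ck\|x\|_k$ values. Its entropy is $H_k(x^\perp)\geq\kappa k-C$, by Lemma \ref{lem:entropy}(ii).
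\end{proof}

Fix $C_1$ such that $R_k\geq13S^2$ whenever $S\geq2$ and $k\geq C_1\log S$. By (ii),
\begin{equation}\label{eq:inj}
\text{if $k\geq C_1\log n$, then a point of $\bT_n^*$ is determined by its first $k$ digits.}
\end{equation}
This arithmetic separation replaces the expansiveness used in \cite{DM}. The conclusion is now as in \cite{CDG}, in the form given in \cite[Section 4]{EV}.

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $k=\lceil C_1\log n\rceil$. By \eqref{eq:inj}, the nonzero points of $\bT_n^*$ begin with distinct nonzero words of length $k$. Using \eqref{eq:parseval}, Lemma \ref{lem:digits}(i) and H\"older's inequality,
\[
4\Delta_n(rk+d)^2\leq\sum_{\xi\neq0}\prod_{i<r}e^{-cw_k(M^{ik}\xi)}\leq\sum_{\xi\neq0}e^{-crw_k(\xi)}\leq(1+Ce^{-cr})^k-1 .
\]
This tends to $0$ if $r$ is a large multiple of $\log k$.
\end{proof}

\section{Mixing at the entropic time: proof of Theorem \ref{thm:cutoff}(ii)}\label{sec:cutoff}

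\paragraph{Main idea of the proof.}
We split the increments at random into a small part and a large part. The sum over the large part is unlikely to lie on any given hypersurface of degree at most $n$. By the determinant method, its law modulo a typical $n$ is then close to a measure of density at most $K=e^{O((\log\log n)^3)}$ with respect to $U$. For a fixed splitting, the small part need not damp all Fourier coefficients. However, for typical $n$ every nonzero frequency has many nonzero digits, and a random small part is very likely to meet enough of them. Averaging over the splitting before taking the $\ell^2$ norm thus gains more than the factor $K$.

\medskip

Throughout this section $N$ is large, and
\[
L:=\log N,\qquad\ell:=\log L,\qquad t:=\Big\lceil\kappa^{-1}L+\tfrac12\sqrt L\,\ell^4\Big\rceil,\qquad\epsilon:=\ell^2/\sqrt L .
\]
A subset of $[1,N]$ is \emph{negligible} if it has $O(N/L^2)$ elements. By monotonicity in $t$ and summation over dyadic ranges, it suffices to prove that $\Delta_n(t)\leq C/L$ for all admissible $n\in(N/2,N]$ outside a negligible set.

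\subsection{Erasing increments}

For $J\subseteq\{0,\dots,t-1\}$, let $Y_J:=\sum_{j\in J}A^jB_j$, and let $P_J$ be the law of $Y_J\bmod n$. Let $I$ be a random set containing each of $0,\dots,t-1$ independently with probability $\epsilon$, and let $I^c$ be its complement.

\begin{prop}\label{prop:erase}
Let $K>0$ and $\beta_J(n):=\sum_{x\in\bT_n}(P_J(x)-Kn^{-d})_+$. Then
\[
\Delta_n(t)\leq\bE\,\beta_{I^c}(n)+\frac{\sqrt K}2\max_{\xi\in\bT_n^*\smallsetminus\{0\}}\exp\Big(-\frac\epsilon2\sum_{j<t}f(M^j\xi)\Big).
\]
\end{prop}

\begin{proof}
Put $Q_J:=\min(P_J,Kn^{-d})$, so that $\sum_\xi|\widehat{Q_J}(\xi)|^2\leq K$ by Parseval. Let $Q:=\bE[P_I*Q_{I^c}]$ and $\beta:=\bE\,\beta_{I^c}(n)$. Since $P^t=P_I*P_{I^c}$ for every $I$, we have $Q\leq P^t$, and $Q$ has mass $1-\beta$. By Cauchy--Schwarz,
\[
|\hat Q(\xi)|^2\leq\bE|\widehat{P_I}(\xi)|^2\;\bE|\widehat{Q_{I^c}}(\xi)|^2,
\qquad\text{where}\quad
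\bE|\widehat{P_I}(\xi)|^2=\prod_{j<t}\big(1-\epsilon f(M^j\xi)\big).
\]
Summing over $\xi\neq0$ and using \eqref{eq:parseval}, we get
\[
\|Q-(1-\beta)U\|_1^2\leq K\max_{\xi\neq0}\exp\Big(-\epsilon\sum_{j<t}f(M^j\xi)\Big).
\]
Finally, $\|P^t-U\|_1\leq2\beta+\|Q-(1-\beta)U\|_1$.
\end{proof}

\subsection{Frequencies with few nonzero digits}

\begin{lem}\label{lem:fractions}
Let $S\geq1$ and suppose $R_k\geq13S$. Among the points of $\bT^d$ of order at most $S$, at most $1+CS^2/R_k$ begin with a given word of $k$ digits.
\end{lem}

\begin{proof}
Suppose there are at least two such points, and let $x_*$ be the representative $x_0$ of one of them. Write the representative of each as $r/s$, where $s\leq S$ is its order and $r\in\bZ^d$. The vectors $(s,r)$ are pairwise non-proportional. By Lemma \ref{lem:digits}(ii) they lie in the symmetric convex body
\[
\cK:=\{(s,r)\in\bR\times\bR^d:\ |s|\leq S,\ \|r-sx_*\|_k\leq S\}.
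\]
So $E:=\cK\cap\bZ^{d+1}$ spans a space of dimension $m\geq2$. Choose a basis $v_1,\dots,v_m\in E$ of this space whose parallelepiped has maximal volume. By Cramer's rule, every point of $E$ has coordinates in $[-1,1]$ in this basis.

Let $q=\lfloor R_k/(13S)\rfloor$. The integer points $v+3iv_1+3jv_2$, with $v\in E$ and $0\leq i,j<q$, are distinct and belong to $6q\cK$. Two integer points of $6q\cK$ with the same first coordinate differ by $(0,x)$ with $\|x\|_k\leq12qS<R_k$, so they are equal. Hence $q^2|E|\leq12qS+1$, and $|E|\leq CS^2/R_k$.
\end{proof}

\begin{prop}\label{prop:weight}
For all admissible $n\leq N$ outside a negligible set, every nonzero $\xi\in\bT_n^*$ satisfies $w_{t-d}(\xi)>\sqrt L\,\ell^2$.
\end{prop}

\begin{proof}
Put $t'=t-d$ and $u=\sqrt L\,\ell^2$. Call an admissible $s\geq2$ \emph{bad} if some $\xi$ of order exactly $s$ has $w_{t'}(\xi)\leq u$. Every exceptional $n$ has a bad divisor. So it suffices to show that the sum of $1/s$ over bad $s\leq N$ is $O(L^{-2})$.

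Let $S\in[2,2N]$ be a power of $2$, and let $k=\min(t',\lceil C_1\log S\rceil)$. By Lemma \ref{lem:digits}(iii),
\begin{equation}\label{eq:Rt}
R_{t'}\geq N\exp(\kappa\sqrt L\,\ell^4/3).
\end{equation}
In particular $R_k\geq13S$, whichever term achieves the minimum.

Let $s\in(S/2,S]$ be bad, with witness $\xi$. The first $t'$ digits of $\xi$ contain at least $t'/(2k)$ disjoint blocks of length $k$. One of these has at most
\[
b:=2uk/t'\leq C\ell^2L^{-1/2}\log S
\]
nonzero digits. Applying a power of $M$, we find a point $\xi'$ of order $s$ with $w_k(\xi')\leq b$. If $S\leq L^4$, then $k<t'$ and $b<1$, so $\xi'$ has the same first $k$ digits as $0$. This contradicts \eqref{eq:inj}, so such ranges contain no bad integer.

In general, the number of words of length $k$ with at most $b$ nonzero digits is at most
\[
(Ck)^b\leq\exp(C\ell^3L^{-1/2}\log S)\leq\min\big(S^{1/2},\exp(C\sqrt L\,\ell^3)\big).
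\]
By Lemma \ref{lem:fractions}, each word accounts for at most $1+CS^2/R_k$ values of $s$. If $k<t'$, this is $O(1)$. If $k=t'$, we use \eqref{eq:Rt}. In both cases $(S/2,S]$ contains at most $CS^{1/2}+SL^{-3}$ bad integers. Divide by $S/2$ and sum over the $O(L)$ powers of $2$ in $(L^4,2N]$.
\end{proof}

\subsection{The determinant method}

For a set $T\subseteq\bC^d$ and a real number $D\geq0$, let $\HF_T(D)$ be the dimension of the space of restrictions to $T$ of polynomials of degree at most $D$. This Hilbert function is increasing in $T$ and $D$, and subadditive in $T$. For finite $T\subset\bZ^d$ and $m\geq1$, set
\[
\HF_T(m,D):=\sum_{a\in\bZ^d/m\bZ^d}\HF_{T\cap a}(D).
\]
It does not decrease when $m$ is replaced by a multiple. For $D<1$ it equals $|T\bmod m|$.

\begin{lem}\label{lem:det}
Let $T\subset\bZ^d\cap[-R,R]^d$ with $R\geq1$. For all $m\geq1$ and $D,E>0$,
\[
\sum_{p\text{ prime}}\big(\HF_T(m,D)-\HF_T(mp,E)\big)_+\log p\leq\frac DE\,|T|\log(2^dR).
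\]
\end{lem}

\begin{proof}
Summing over the classes modulo $m$ reduces the claim to $m=1$. The matrix $(y^\alpha)$, indexed by $y\in T$ and by the monomials of degree at most $D$, has rank $r=\HF_T(D)$. Note that $r\leq\min(|T|,2^{dD})$. A nonzero $r\times r$ minor $\delta$ therefore satisfies
\[
|\delta|\leq r^rR^{Dr}\leq(2^dR)^{D|T|}.
\]
On each class modulo $p$, replace every monomial by its Taylor polynomial of degree $\lfloor E\rfloor$ at an integer point of that class. The new matrix has integer entries and rank at most $r_p:=\HF_T(p,E)$. It is congruent to the old one modulo $p^{\lfloor E\rfloor+1}$. By multilinearity, $p^{(\lfloor E\rfloor+1)(r-r_p)_+}$ divides $\delta$. This holds for all $p$, and the lemma follows.
\end{proof}

We apply the lemma to the prime factors of $n$ one after the other. Let $D_0:=\lfloor\frac12Ne^{-\ell^3}\rfloor$.

\begin{prop}\label{prop:det}
There is a negligible set $\cE$ such that, for all $a\geq1$ and $T\subset\bZ^d\cap[-N^a,N^a]^d$,
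\[
\sum_{n\in(N/2,N]\smallsetminus\cE}\big(\HF_T(D_0)-|T\bmod n|\big)_+\leq\frac{CaN|T|}{L^3}.
\]
\end{prop}

\begin{proof}
Let $g$ be the completely multiplicative function with $g(p)=\min(p,L^6)$, and let $\cE:=\{n\leq N:g(n)>e^{\ell^3}\}$. With $\eta=\log(3/2)/(6\ell)$ we have $g(p)^\eta\leq3/2$. Mertens' estimate gives
\[
|\cE|\leq Ne^{-\eta\ell^3}\sum_{n\leq N}\frac{g(n)^\eta}n\leq Ne^{-\eta\ell^3}\prod_{p\leq N}\Big(1-\frac3{2p}\Big)^{-1}\leq CNL^{3/2}e^{-c\ell^2},
\]
so $\cE$ is negligible.

Put $D(m):=D_0\,g(m)/m$ and $\Phi(m):=\HF_T(m,D(m))$. Then $\Phi(1)=\HF_T(D_0)$. For $n\in(N/2,N]\smallsetminus\cE$ we have $D(n)<1$, so $\Phi(n)=|T\bmod n|$.

If $p\leq L^6$, then $D(mp)=D(m)$ and $\Phi(mp)\geq\Phi(m)$. If $S<p\leq2S$ with $S\geq L^6$, then $D(mp)\geq D(m)L^6/(2S)$. Taking this last quantity for $E$ in Lemma \ref{lem:det} gives
\[
\sum_{S<p\leq2S}\frac{(\Phi(m)-\Phi(mp))_+}p\leq\frac{Ca|T|}{L^5}.
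\]
There are $O(L)$ such ranges up to $N$, and $\sum_{m\leq N}1/m=O(L)$. Telescoping along a prime factorization of each $n$, we obtain
\[
\sum_{n\leq N}(\Phi(1)-\Phi(n))_+\leq\sum_{mp\leq N}\frac N{mp}\,(\Phi(m)-\Phi(mp))_+\leq\frac{CaN|T|}{L^3}.\qedhere
\]
\end{proof}

\subsection{End of the proof}

To use Proposition \ref{prop:det}, we need samples of the walk to have a nearly maximal Hilbert function. This comes from the following zero estimate, proved in Section \ref{sec:zero}.

\begin{prop}\label{prop:zero}
Let $\alpha>0$, and let $t$ be large enough in terms of $d$ and $\alpha$. Let $Z=Z_1+\dots+Z_t$ be a sum of independent random vectors in $\bZ^d$, where all atoms of the $Z_j$ have mass at least $\alpha$. Suppose that
\[
H(Z\bmod V)\geq\sigma\codim V\qquad\text{for every subspace }V\subseteq\bQ^d .
\]
Then $\bP(F(Z)=0)\leq t^{-2}$ for every nonzero complex polynomial $F$ of degree at most $\exp(\sigma-4d\sqrt t\log^2t)$.
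\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:cutoff}(ii)]
Let $m=\binom{D_0+d}d$ be the dimension of the space of polynomials of degree at most $D_0$. We apply Proposition \ref{prop:erase} with $K:=N^d/m\leq Ce^{d\ell^3}$.

Fix $J\subseteq\{0,\dots,t-1\}$ with $|J^c|\leq2\epsilon t=O(\sqrt L\,\ell^2)$. By Lemma \ref{lem:entropy}(ii), every proper subspace $V$ satisfies
\[
H(Y_J\bmod V)\geq H_t(V)-|J^c|H(\mu)\geq\big(L+\kappa\sqrt L\,\ell^4/3\big)\codim V .
\]
Apply Proposition \ref{prop:zero}, taking the summands outside $J$ to be zero. Since $\sqrt t\log^2t=O(\sqrt L\,\ell^2)$, a nonzero polynomial of degree at most $N$ vanishes at $Y_J$ with probability at most $t^{-2}$.

Draw $m$ independent copies of $Y_J$ in turn, and let $T$ be the set of their values. Before each draw, some nonzero polynomial of degree at most $D_0$ vanishes on all the previous ones. So each draw increases the Hilbert function with probability at least $1-t^{-2}$, and
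\[
\bE\,\HF_T(D_0)\geq(1-t^{-2})m .
\]
On the other hand, for $n\leq N$ we have $Kn^{-d}\geq1/m$, so
\[
\bE|T\bmod n|\leq\sum_{x\in\bT_n}\min(1,mP_J(x))\leq(1-\beta_J(n))m .
\]
Since $t=O(L)$, all points of $T$ have norm at most $N^C$. Taking expectations in Proposition \ref{prop:det} yields
\[
\sum_{n\in(N/2,N]\smallsetminus\cE}(\beta_J(n)-t^{-2})_+\leq CN/L^3 .
\]

Now average over $J=I^c$ on the event $|I|\leq2\epsilon t$, whose complement has probability at most $e^{-\epsilon t/3}$. By Markov's inequality, all $n\in(N/2,N]$ outside a negligible set satisfy
\[
\bE\,\beta_{I^c}(n)\leq L^{-1}+t^{-2}+e^{-\epsilon t/3}\leq C/L .
\]
By Proposition \ref{prop:weight} and Lemma \ref{lem:digits}(i), for admissible $n$ outside another negligible set we have $\epsilon\sum_{j<t}f(M^j\xi)\geq c\ell^4$ for all nonzero $\xi\in\bT_n^*$. Proposition \ref{prop:erase} then gives
\[
\Delta_n(t)\leq C/L+C\exp(d\ell^3-c\ell^4)\leq C/L .\qedhere
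\]
\end{proof}

\section{Slow moduli: proof of Theorem \ref{thm:slow}}\label{sec:slow}

As in \cite{CDG}, we test the walk against the sum of the characters along a short periodic orbit. We build this orbit from a homoclinic orbit that avoids the zeros of $\hmu$. For this we use a theorem of Schmidt \cite{Sch}. It implies that if $a_1,\dots,a_r,\zeta_1,\dots,\zeta_r$ are nonzero complex numbers, and no ratio $\zeta_i/\zeta_j$ with $i\neq j$ is a root of unity, then the number of $m\in\bZ$ with $\sum_ia_i\zeta_i^m=0$ is bounded in terms of $r$ alone.

\paragraph{A homoclinic orbit.}
Split the first basis vector as $e_1=v_s+v_u$ along the stable and unstable subspaces of $M$. Put $v_j=M^jv_s$ for $j\geq0$ and $v_j=-M^jv_u$ for $j<0$. Then $|v_j|\leq C\lambda^{|j|}$ for some $\lambda<1$. Moreover $Mv_j=v_{j+1}$, except that $Mv_{-1}=v_0-e_1$. No positive integer multiple of $v_0$ lies in $\bZ^d$, because the stable and unstable subspaces contain no nonzero integer vector.

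The coordinates of $v_s$ are algebraic. Choose a positive multiple $q$ of $\det(\Id-A)$ such that those of $qv_s$ are algebraic integers. For $b\in\bZ^d$ and $j\in\bZ$, the number $\langle b,qv_j\rangle$ is then an algebraic integer, so it is either an integer or irrational. After merging equal exponentials, Schmidt's theorem shows that $m\mapsto\hmu(mqv_j)$ has at most $C$ zeros, uniformly in $j$. It has none in $[1,m_0]$ if $|j|\geq C\log m_0$. So only $O(\log m_0)$ integers in $[1,m_0]$ are zeros for some $j$. We can thus fix $m\geq1$ such that the points $y_j:=mqv_j$ satisfy
\[
\prod_{j\in\bZ}|\hmu(y_j)|>0 .
\]

\paragraph{The moduli.}
For a large prime $k$, let $n=|\det(\Id+A+\dots+A^{k-1})|$. By hyperbolicity, $ck\leq\log n\leq Ck$. If a prime $p$ divides $n$, then $A\bmod p$ has an eigenvalue $\zeta$, of degree at most $d$ over $\mathbb F_p$, with $1+\zeta+\dots+\zeta^{k-1}=0$. Either $\zeta=1$ and $p=k$, or $\zeta$ has order $k$ and $k<p^d$. So for large $k$ the integer $n$ is coprime with any given integer. In particular it is admissible for the original pair $(A,\mu)$.

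For $j\in\bZ/k\bZ$, let $\xi_j:=\sum_{i\in\bZ}y_{j+ik}\in\bR^d$. Then $M\xi_j\equiv\xi_{j+1}\bmod\bZ^d$ and $(\Id-M^k)\xi_0=mqe_1$. By the choice of $q$, each $\xi_j$ defines a point of $\bT_n^*$. For $|j|<k/2$ we have $|\xi_j-y_j|\leq C\lambda^{k/2}$. Hence, for large $k$ and a constant $\gamma\in(0,1)$,
\[
\sum_{j\bmod k}|\xi_j|\leq C,\qquad\prod_{j\bmod k}|\hmu(\xi_j)|\geq\gamma .
\]
As $k\to\infty$, we have $\xi_0\to y_0\notin\bZ^d$ and $\xi_{(k-1)/2}\to0$. So the orbit is not a fixed point. Since $k$ is prime, it consists of $k$ distinct nonzero frequencies.

\paragraph{The test function.}
Let $\varphi(x)=\sum_{j\bmod k}e^{2i\pi\langle x,\xi_j\rangle}$. Under $U$ it has mean $0$ and variance $k$. Under $P^{rk}$ its mean has modulus at least $k\gamma^r$. To bound its variance, note that
\[
|\hmu(\xi-\xi')-\hmu(\xi)\overline{\hmu(\xi')}|\leq C|\xi||\xi'|,
\]
as this is the covariance of two variables with standard deviations $O(|\xi|)$ and $O(|\xi'|)$. Comparing the Fourier products factor by factor gives
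\[
\Var\varphi(X_{rk})\leq Cr\sum_{a,b,j\bmod k}|\xi_{a+j}||\xi_{b+j}|\leq Crk .
\]
Take $r=\lfloor\log k/(4\log\gamma^{-1})\rfloor$, so that $k\gamma^r\geq k^{3/4}$. By Chebyshev's inequality, the event $\{|\varphi|\geq k^{3/4}/2\}$ has probability $1-o(1)$ under $P^{rk}$ and $o(1)$ under $U$. Since $rk\geq c\log n\log\log n$, Theorem \ref{thm:slow} follows. \qed

\section{The zero estimate}\label{sec:zero}

It remains to prove Proposition \ref{prop:zero}. We shall cover most values of $Z$ by a variety of economical dimension and degree, and show that $Z$ usually lies on only one of its components. That component must move with $Z$ when one summand is changed. Counting its translates then bounds the entropy of $Z$ modulo its stabilizer.

\subsection{Hilbert functions}

A \emph{$k$-variety} is a Zariski closed subset of $\bC^d$, possibly empty, all of whose irreducible components have dimension $k$. Its degree is the sum of their degrees. In this subsection $D,E,q$ are positive integers, and $C$ depends only on $d$.

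Chardin \cite{Cha} proved that every $k$-variety $W$ satisfies
\begin{equation}\label{eq:chardin}
\HF_W(D)\leq\deg W\binom{D+k}k .
\end{equation}
We also have, for any set $W$,
\begin{equation}\label{eq:doubling}
\HF_W(qD)\leq q^d\,\HF_W(D).
\end{equation}
Indeed, fix a graded monomial order. Then $\HF_W(D)$ counts the monomials of degree at most $D$ that are not leading monomials of polynomials vanishing on $W$. This set of monomials is closed under taking divisors, and the map $\alpha\mapsto\lfloor\alpha/q\rfloor$ on exponents is $q^d$-to-one.

The following converse to \eqref{eq:chardin} is a form of a theorem of Chardin and Philippon \cite{CP}. We give a proof because we need it for reducible varieties.

\begin{lem}\label{lem:CP}
Let $W^*$ be the common zero set of a family of polynomials of degree at most $D$. Let $W$ be a union of $k$-dimensional irreducible components of $W^*$. Then
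\[
\HF_W(dD+E)\geq\deg W\binom{E+k}k .
\]
\end{lem}

\begin{proof}
The case $k=d$ is clear, so let $m=d-k\geq1$. In generic linear coordinates $(u,x)\in\bC^k\times\bC^m$, a generic fibre $\{u=u_0\}$ meets $W$ transversally in a set $S$ of $\deg W$ points, none of which lies on another component of $W^*$. Restrict $m$ generic linear combinations of the given polynomials to this fibre. We obtain a map $F:\bC^m\to\bC^m$ of degree at most $D$ with an isolated zero at each point of $S$.

Define
\[
G(x,z):=\det\int_0^1F'(z+s(x-z))\,ds .
\]
This polynomial has degree at most $dD$, and $G(z,z)=\det F'(z)$. The matrix in its definition maps $x-z$ to $F(x)-F(z)$, so $G(x,z)=0$ if $F(x)=F(z)$ and $x\neq z$. For $y\in S$ and a small regular value $\eta$ of $F$, let $S_y(\eta)$ be the nonempty set of solutions of $F=\eta$ near $y$. The polynomial
\[
x\mapsto\sum_{z\in S_y(\eta)}\frac{G(x,z)}{\det F'(z)}
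\]
equals $1$ on $S_y(\eta)$ and $0$ on $S_{y'}(\eta)$ for $y'\neq y$. Each of its coefficients has the form $\sum_z g(z)/\det F'(z)$ for a fixed polynomial $g$. As $\eta\to0$, such a sum converges to the local residue of $g\,dz/(F_1\cdots F_m)$ at $y$ \cite[Chapter 5, \S1]{GH}. In the limit we get a polynomial $b_y$ of degree at most $dD$, equal to $1$ at $y$ and to $0$ on the rest of $S$.

By transversality, the $b_y$ remain linearly independent on the fibres of $W$ above a neighbourhood of $u_0$. So the functions $b_y(x)u^\alpha$, with $y\in S$ and $u^\alpha$ of degree at most $E$, are linearly independent on $W$.
\end{proof}

The next proof uses the closure of a set in bounded degree, a notion studied in \cite{NW}.

\begin{lem}\label{lem:cross}
Let $W$ be a $k$-variety with $1\leq k<d$, and let $D,q\geq1$. The points lying on two or more components of $W$ are contained in $W_{k-1}\cup\dots\cup W_d$, where $W_j$ is a $j$-variety and
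\[
\frac{\deg W_{k-1}}{\deg W}\leq CqD,\qquad\frac{\deg W_k}{\deg W}\leq\frac Cq,\qquad\frac{\deg W_j}{\deg W}\leq CD^{k-j}\quad(j>k).
\]
\end{lem}

\begin{proof}
Let $W^*$ be the common zero set of the polynomials of degree at most $D$ that vanish on $W$. Then $\HF_{W^*}(D)=\HF_W(D)$. For $j>k$, let $W_j$ be the union of the $j$-dimensional components of $W^*$. By Lemma \ref{lem:CP}, \eqref{eq:doubling} and \eqref{eq:chardin},
\[
\deg W_j\binom{D+j}j\leq\HF_{W^*}((d+1)D)\leq(d+1)^d\deg W\binom{D+k}k,
\]
which gives the third bound.

Let $W'$ be the union of the components of $W$ that are contained in no $W_j$ with $j>k$. These are components of $W^*$. Examine them in any order. \emph{Keep} a component $\Gamma$ if some polynomial $F_\Gamma$ of degree at most $(d+q)D$ vanishes on all previously kept components but not on $\Gamma$. Let $W''$ be the union of the kept components, and $W_k$ the union of the other components of $W'$. A polynomial of degree at most $(d+q)D$ that vanishes on $W''$ vanishes on $W'$. Hence
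\[
\deg W'\binom{qD+k}k\leq\HF_{W'}((d+q)D)=\HF_{W''}((d+q)D)\leq\deg W''\binom{(d+q)D+k}k .
\]
It follows that $\deg W''\geq(q/(d+q))^k\deg W'\geq(1-d^2/q)\deg W'$, which gives the second bound.

Finally, let $W_{k-1}$ be the union of the sets $\Gamma\cap\{F_\Gamma=0\}$ over kept $\Gamma$. B\'ezout's theorem gives the first bound. Consider a point on two components of $W$ that lies outside $W_k\cup\dots\cup W_d$. Both components were kept. If $\Gamma$ is the later one, $F_\Gamma$ vanishes on the earlier one, so the point lies in $W_{k-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:zero}}

Here constants depend only on $d$ and $\alpha$. Put $\theta=t^{-2}$ and $\rho=\sqrt t\log^2t$. We may assume $\sigma\geq4d\rho$, since otherwise $F$ is constant. For $0\leq j\leq d$, let $\delta_j$ be the least degree of a $j$-variety that contains $Z$ with probability at least $\theta$. Set
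\[
a_j:=\log\delta_j-(d-j)\sigma+4\rho j(d-j),
\]
and let $k$ minimize $a_j$. It suffices to prove
\begin{equation}\label{eq:goal}
a_k\geq-2\rho .
\end{equation}
Indeed, we then have $a_{d-1}\geq-2\rho$, so $\log\delta_{d-1}>\sigma-4d\rho$, which gives the proposition. Since $a_d=0$, we may assume $k<d$. With $\lambda:=\sigma-4\rho(2k-d)\geq0$, the inequalities $a_j\geq a_k$ read
\begin{equation}\label{eq:convex}
\delta_j\geq\delta_k\exp\big((k-j)\lambda+4\rho(j-k)^2\big).
\end{equation}

\paragraph{Step 1: covering most values of $Z$.}
Let $W^0$ be a $k$-variety of degree $\delta_k$ with $\bP(Z\in W^0)\geq\theta$. Let $\Sigma:=\bigcup_j(\supp Z_j-\supp Z_j)$. This set contains $0$ and has at most $t/\alpha^2$ elements.

Consider the Hamming distance from $(Z_1,\dots,Z_t)$ to the set of possible outcomes whose sum lies in $W^0$. By the bounded differences inequality \cite{BLM}, it deviates from its mean by $s$ or more in a given direction with probability at most $e^{-2s^2/t}$. It vanishes with probability at least $\theta$, so its mean is at most $\sqrt{t\log t}$. It therefore exceeds $r:=\lceil2\sqrt{t\log t}\rceil$ with probability at most $\theta$. Define the $k$-varieties
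\[
W:=W^0+\underbrace{\Sigma+\dots+\Sigma}_{r\text{ times}},\qquad W^+:=W+\Sigma\supseteq W .
\]
Then $\bP(Z\in W)\geq1-\theta$. For large $t$, also $\deg W\leq\deg W^+\leq|\Sigma|^{r+1}\delta_k\leq e^\rho\delta_k$.

\paragraph{Step 2: uniqueness of the component.}
Call a point $z$ \emph{good} if it belongs to $W$ and lies on exactly one component of $W^+$. Denote this component by $\Gamma(z)$; it is also a component of $W$. We claim that
\begin{equation}\label{eq:good}
\bP(Z\text{ is good})\geq1-(d+2)\theta .
\end{equation}
If $k=0$, the components are disjoint and this follows from Step 1. Otherwise, apply Lemma \ref{lem:cross} to $W^+$ with $D=\lceil e^\lambda\rceil$ and $q=\lceil e^{2\rho}\rceil$. It gives
\[
\deg W_{k-1}\leq Ce^{\lambda+3\rho}\delta_k,\qquad\deg W_k\leq Ce^{-\rho}\delta_k,\qquad\deg W_j\leq Ce^{(k-j)\lambda+\rho}\delta_k\quad(j>k).
\]
For large $t$, comparison with \eqref{eq:convex} shows that $\deg W_j<\delta_j$ for all $j\geq k-1$. So $\bP(Z\in W_j)<\theta$ for each of these $j$, and \eqref{eq:good} follows.

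\paragraph{Step 3: the component moves with $Z$.}
Suppose that $z$ and $z'$ are good and $z'-z\in\Sigma$. Then $\Gamma(z)+z'-z$ is a component of $W^+$ through $z'$. By uniqueness, $\Gamma(z')-z'=\Gamma(z)-z$.

Replace $Z_1,\dots,Z_t$ by independent copies, one at a time. This produces $t+1$ sums, each distributed as $Z$, leading from $Z$ to an independent copy $Z'$ by steps in $\Sigma$. By \eqref{eq:good}, they are all good with probability at least $1-(t+1)(d+2)\theta\geq1/2$. On this event $\Gamma(Z)-Z=\Gamma(Z')-Z'$. Fixing a suitable value of $Z'$, we obtain a deterministic irreducible $k$-variety $\Gamma_0$ such that
\begin{equation}\label{eq:translate}
\bP(\Gamma_0+Z\text{ is a component of }W)\geq1/2 .
\end{equation}

\paragraph{Step 4: the stabilizer.}
Let $V:=\{v\in\bQ^d:\Gamma_0+v=\Gamma_0\}$. If $v\in V\smallsetminus\{0\}$ and $x\in\Gamma_0$, the line $x+\bC v$ meets $\Gamma_0$ in infinitely many points, so it is contained in $\Gamma_0$. Hence the group $V$ is a subspace of $\bQ^d$, and $\Gamma_0$ contains a translate of its complex span. In particular $\dim V\leq k$.

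Distinct classes modulo $V$ give distinct translates of $\Gamma_0$. By \eqref{eq:translate}, the law $p$ of $Z\bmod V$ gives mass at least $1/2$ to a set of at most $\deg W$ elements. So $-\log p(Z\bmod V)\leq\log(4\deg W)$ with probability at least $1/4$. Lemma \ref{lem:var} and Chebyshev's inequality now give
\[
(d-k)\sigma\leq H(Z\bmod V)\leq\log(4\deg W)+C\sqrt t\leq\log\delta_k+2\rho
\]
for large $t$. This proves \eqref{eq:goal}, and with it Proposition \ref{prop:zero}. \qed

\end{document}
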